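\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\trdeg}{tr.deg}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[The $2$-rank and the $u$-invariant of function fields]{The $2$-rank and the $u$-invariant of Function Fields over Complete Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic $0$ with residue field $\kappa$ of characteristic $2$, and let $F/K$ be finitely generated of transcendence degree $t$. For $t=1$ we prove that $u(F)\leq 8[\kappa:\kappa^2]$, as conjectured by Parimala and Suresh. For arbitrary $t$ we prove that $u(F)\leq 2^{t+2}[\kappa:\kappa^2]+c_t$, where $c_t$ is explicit and depends only on $t$. The coefficient $2^{t+2}$ is optimal. In particular, $u(F)$ is finite if and only if $\kappa$ has finite $2$-rank. When $\chr(\kappa)\neq 2$, we bound $u(F)$ for every $t$ in terms of the $u$-invariants of function fields over $\kappa$.
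\end{abstract}

\maketitle

\section{Introduction}

The $u$-invariant $u(F)$ of a field $F$ is the supremum of the dimensions of the anisotropic nonsingular quadratic forms over $F$. In characteristic $2$ it is controlled by the $2$-rank, since $u(F)\leq 2[F:F^2]$ (see \cite{MMW}). Let $K$ be a complete discretely valued field with residue field $\kappa$ of characteristic $2$, and let $F/K$ be finitely generated of transcendence degree $t$. If $\chr(K)=2$, this inequality reads $u(F)\leq 2^{t+2}[\kappa:\kappa^2]$. Parimala and Suresh conjectured that for $t=1$ the same bound holds when $\chr(K)=0$ (see \cite{PS14} and the introduction of \cite{PS15}).

They proved the conjecture for perfect $\kappa$ in \cite{PS14}. For $\kappa$ of finite $2$-rank they obtained in \cite{PS15} a finite but much larger bound, by way of symbol lengths. For finite $\kappa$ the bound $2^{t+2}$ holds for all $t$ by Leep \cite{Leep}, who builds on Heath-Brown \cite{HB}. For $t\geq2$ and general $\kappa$ of finite $2$-rank, we know of no earlier proof even that $u(F)$ is finite.

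Here we prove the conjecture (Theorem \ref{Curves}). For arbitrary $t$ we show that
$$u(F)\leq 2^{t+2}[\kappa:\kappa^2]+2^{t+1}m_t,\qquad\text{where}\quad m_t=(4t+1)(t+1)\binom{2t+1}{t}$$
(Corollary \ref{Dyadic}). We do not know whether the second term can be removed when $t\geq 2$. The proof also applies when $\chr(\kappa)\neq2$. There it extends the bound of Harbater, Hartmann and Krashen \cite{HHK} from curves to all dimensions, with the same additive term (Corollary \ref{Nondyadic}).

Our local argument resembles the idea by which Chapman and McKinnie \cite{CM} bound symbol lengths in characteristic $2$: a quadratic form collapses once the square roots of its coefficients are adjoined, and this extension is purely inseparable. The $2$-rank limits how many independent roots there are. In characteristic $0$ there are no inseparable extensions, but the identity $\sum a_ix_i^2=(\sum\sqrt{a_i}\,x_i)^2$ survives modulo $2$. This suffices to bound the $u$-invariant of every completion of $F$, including those with defect. For curves we then apply a local-global principle of Mehmeti \cite{Meh}. In higher dimension we prove a new one, for quadratic bundles of large local Witt index (Theorem \ref{Global}).

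\section{Preliminaries}

From now on $K$ is a complete discretely valued field of characteristic $0$, with valuation ring $O$, uniformizer $\pi$ and residue field $\kappa$. All absolute values on extensions of $K$ are real-valued and extend that of $K$. We write $u_j(K)$ for the supremum of $u(E)$, where $E$ runs over the completions, at such absolute values, of the finitely generated extensions of $K$ of transcendence degree at most $j$. If $E$ is one of these fields and $\widetilde E$ is its residue field, Abhyankar's inequality says that
\begin{equation}\label{Abh}
\dim_{\mathbb Q}\bigl((|E^\times|/|K^\times|)\otimes\mathbb Q\bigr)+\trdeg(\widetilde E/\kappa)\leq j.
\end{equation}
Call positive real numbers \emph{independent} if they are multiplicatively independent modulo $|K^\times|$. Since $|K^\times|$ is countable, a finite independent family can be enlarged by a number from any given open interval of $\mathbb R_{>0}$. By \eqref{Abh}, at most $j$ members of an independent family lie in $|E^\times|$.

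A finite-dimensional ultrametric normed space over a complete field has, for each $\eta<1$, a basis $(b_i)$ with $\|\sum c_ib_i\|\geq\eta\max\|c_ib_i\|$ for all scalars $c_i$. Over $K$, which is spherically complete, one can take $\eta=1$, and such a basis is called orthogonal (see \cite[Chapter 2]{BGR}).

The polar form of a quadratic form $q$ is $b(x,y)=q(x+y)-q(x)-q(y)$. A possibly degenerate quadratic space \emph{contains $m$ hyperbolic planes} if it has a subspace $H$ isometric to the orthogonal sum of $m$ of them. In that case the kernel of any linear form contains $m-1$ hyperbolic planes. Indeed, on $H$ the linear form equals $b(a,\cdot)$ for some $a\in H$. By Witt's theorem $a$ lies in a hyperbolic plane of $H$, and we take the orthogonal complement of this plane in $H$.

Let $X$ be an integral projective $K$-scheme of dimension $t$. A point $z$ of the Berkovich space $X^\an$ is a point $x\in X$ together with an absolute value on its residue field $K(x)$. The completion of $K(x)$ is denoted by $\cH(z)$. For an affine open $Y\subseteq X$, the set $Y^\an$ is open and has the weakest topology making $z\mapsto|h(z)|$ continuous for all $h\in\cO(Y)$. The space $X^\an$ is compact and Hausdorff (see \cite[Section 3.4]{Ber}).

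For a section $s$ of a line bundle, $X_s$ is the Zariski open set where $s\neq0$. Global sections $s_1,\dots,s_p$ without common zero define a continuous metric on their line bundle by $\|s\|=|s|/\max|s_i|$. Every line bundle is a difference of two globally generated ones, and so admits a continuous metric.

\section{The $u$-invariant of Completions}

In this section $\chr(\kappa)=2$. We bound $u_j(K)$ and deduce the conjecture. In characteristic $2$ one proves $u(E)\leq2[E:E^2]$ by restricting a form to a subspace of half the dimension on which it is additive, and counting dimensions over $E^2$. The next two lemmas are approximate versions of these two steps. The norm in the first one goes back to Springer \cite{Spr}.

\begin{lem}\label{Half}
Let $E$ be a complete extension of $K$ and let $q$ be an anisotropic form of dimension $n$ over $E$. For every $\varepsilon>0$, the form $q$ has a subform $\langle a_1,\dots,a_N\rangle$ with $N=\lceil n/2\rceil$ such that
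\begin{equation}\label{Indep}
\Bigl|\sum a_ix_i^2\Bigr|\geq|\pi|^{\varepsilon}\max|a_ix_i^2|\qquad\text{for all }x_1,\dots,x_N\in E.
\end{equation}
\end{lem}

\begin{proof}
We have $|b(x,y)|^2\leq|q(x)q(y)|$ for all $x,y$. Otherwise $x$ and $y$ are linearly independent and the Newton polygon of $q(x+Ty)$ has two slopes, so this polynomial has a root in $E$. Therefore $\|x\|=|q(x)|^{1/2}$ is an ultrametric norm.

Choose $\eta<1$ with $\eta^{2N}\geq|\pi|^\varepsilon$. For each vector $e\neq0$ there is a linear form $\lambda\neq 0$ with $|\lambda(e)|\geq\eta\|\lambda\|\|e\|$, namely a suitable coordinate in a basis as in Section 2. We choose such pairs $(e_1,\lambda_1),\dots,(e_N,\lambda_N)$ successively, taking $e_{k+1}\neq 0$ in the common kernel of the forms $\lambda_i$ and $b(e_i,\cdot)$ for $i\leq k$. This is possible because $2k<n$.

The $e_i$ are pairwise orthogonal for $b$. Let $x=\sum x_ie_i$. Since $\lambda_1(x)=x_1\lambda_1(e_1)$, both $x_1e_1$ and $x-x_1e_1$ have norm at most $\eta^{-1}\|x\|$. Repeating this with $\lambda_2,\lambda_3,\dots$ gives $\max\|x_ie_i\|\leq\eta^{-N}\|x\|$. Squaring yields \eqref{Indep} with $a_i=q(e_i)$.
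\end{proof}

\begin{lem}\label{Count}
Let $E$ be a completion of an extension $E_0/K$ of transcendence degree at most $j$, and let $0<\varepsilon<1$. If $a_1,\dots,a_N\in E^\times$ satisfy \eqref{Indep}, then $(1-\varepsilon)N\leq2^{j+1}[\kappa:\kappa^2]$.
\end{lem}

\begin{proof}
Changing each $a_i$ by less than $|\pi a_i|$ preserves \eqref{Indep}, so we may assume $a_i\in E_0$. Let $A_D\subseteq E_0$ be the $K$-span of the monomials of degree at most $D$ in the $a_i$. For large $D$, $\dim A_D$ is a polynomial in $D$ of degree at most $j$. Put $V=A_D^N$ and $W=A_{2D+1}$, and define $\Phi:V\to W$ by $\Phi(x)=\sum a_ix_i^2$.

Let $v$ be the additive valuation of $E$ with $v(\pi)=1$, and for $x\in V$ put $w(x)=\frac12\min v(a_ix_i^2)$. Then
\begin{equation}\label{Squeeze}
2w(x)\leq v(\Phi(x))\leq2w(x)+\varepsilon.
\end{equation}
For $s\in\mathbb R$ consider the lattices $V_s=\{w\geq s\}\subseteq V$ and $W_s=\{v\geq s\}\subseteq W$. Take an orthogonal basis $(b_i)$ of $V$. For $0<\delta\leq1$, the $\kappa$-dimension of $V_s/V_{s+\delta}$ is the number of $i$ with $w(b_i)\in[s,s+\delta)+\mathbb Z$. Its mean over $s\in[0,1]$ is therefore $\delta\dim V$. In the same way, $\dim_\kappa W_s/W_{s+1}=\dim W$ for every $s$.

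Since $v(2)\geq1$, the map
$$\overline\Phi:V_s\longrightarrow W_{2s}/W_{2s+1}$$
induced by $\Phi$ is additive. It satisfies $\overline\Phi(cx)=\bar c^{\,2}\,\overline\Phi(x)$ for $c\in O$. Thus $V_s/\ker\overline\Phi$ is a $\kappa$-vector space, and its dimension is the $\kappa^2$-dimension of the image. By \eqref{Squeeze}, $\ker\overline\Phi\subseteq V_{s+(1-\varepsilon)/2}$. Hence
$$\dim_\kappa V_s/V_{s+(1-\varepsilon)/2}\leq[\kappa:\kappa^2]\dim W.$$
Averaging over $s$ gives $\frac{1-\varepsilon}{2}N\dim A_D\leq[\kappa:\kappa^2]\dim A_{2D+1}$. Now let $D\to\infty$.
\end{proof}

\begin{thm}\label{Local}
If $\chr(\kappa)=2$, then $u_j(K)\leq2^{j+2}[\kappa:\kappa^2]$ for every $j\geq0$.
\end{thm}

\begin{proof}
Apply Lemmas \ref{Half} and \ref{Count} to an anisotropic form of dimension $n$, and let $\varepsilon\to0$. This gives $\lceil n/2\rceil\leq2^{j+1}[\kappa:\kappa^2]$.
\end{proof}

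The following principle has no restriction on the residue characteristic. It involves non-discrete valuations, which is why we needed Theorem \ref{Local} for all completions.

\begin{prop}[{\cite[Section 3]{Meh}}]\label{Mehmeti}
Let $F$ be the function field of a curve over a complete, nontrivially valued ultrametric field $k$ with $\chr(k)\neq2$. A quadratic form of dimension at least $3$ over $F$ is isotropic if it is isotropic over the completion of $F$ at every nontrivial valuation of rank one that either extends the valuation of $k$ or is trivial on $k$.
\end{prop}

\begin{thm}\label{Curves}
Suppose $\chr(\kappa)=2$, and let $F$ be the function field of a curve over $K$. Then $u(F)\leq8[\kappa:\kappa^2]$.
\end{thm}

\begin{proof}
By Proposition \ref{Mehmeti} it is enough to prove the bound for the completions listed there. If the valuation extends that of $K$, this is Theorem \ref{Local} with $j=1$. If it is trivial on $K$, the completion is $K'((x))$ with $K'/K$ finite. Then $u(K'((x)))=2u(K')$ by Springer's theorem, and $u(K')\leq 4[\kappa:\kappa^2]$ by Theorem \ref{Local} with $j=0$.
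\end{proof}

\begin{rem}\label{Lower}
Suppose a form $\psi$ over $O$ has anisotropic, possibly singular, reduction. Then its nonzero values have even valuation, so $\psi\perp\pi\psi$ is anisotropic over $K$. Taking for $\psi$ a diagonal form whose entries have $\kappa^2$-linearly independent residues gives $u(K)\geq2[\kappa:\kappa^2]$.

Let $F/K$ be finitely generated of transcendence degree $t$. A smooth closed point of a model gives a valuation on $F$ with value group $\mathbb Z^t$ and residue field $K'$ finite over $K$. Finite extensions preserve the $2$-rank, so $u(F)\geq2^tu(K')\geq2^{t+1}[\kappa:\kappa^2]$.

For $\kappa=\mathbb F_2(\beta_1,\dots,\beta_r)$ we can take for $\psi$ a lift of the anisotropic Pfister form $\langle\langle\beta_1,\dots,\beta_r,1]]$, of dimension $2^{r+1}$. Then $u(K(x_1,\dots,x_t))\geq2^{t+2}[\kappa:\kappa^2]$. In particular, Theorem \ref{Curves} is sharp for every $2$-rank.
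\end{rem}

\section{Covers of $X^\an$}

In this section and the next, $\kappa$ is arbitrary and $X$ is an integral projective $K$-scheme of dimension $t\geq1$. We construct sections whose high powers will serve as a partition of unity on $X^\an$. Boundaries at radii outside the divisible hull of $|K^\times|$ are used for curves in \cite{Meh}. Coloring a cover with $t+1$ colors is a device from dimension theory (see \cite{Ost}).

\begin{lem}\label{Nbhd}
Let $Y\subseteq X$ be Zariski open, let $W\subseteq Y^\an$ be open, and let $z\in W$. There are sections $s_0,\dots,s_p$ of an ample line bundle, without common zero and with $X_{s_0}\subseteq Y$, such that the open sets
$$N(\rho)=\{|s_i|<\rho|s_0|\ \text{ for }1\leq i\leq p\}$$
satisfy $z\in N(1)$ and $\overline{N(2)}\subseteq W$. If $z'$ lies on the boundary of $N(\rho)$, then $\rho\in|\cH(z')^\times|$.
\end{lem}

\begin{proof}
Choose a section $s$ of an ample line bundle with $s(z)\neq0$ and $X_s\subseteq Y$. By shrinking $X_s$ we can invert any finitely many functions that do not vanish at $z$. So we may assume that $W$ contains a neighborhood of $z$ in $X_s^\an$ of the form $\{|h_i|<r_i\text{ for all }i\}$, with $h_i\in\cO(X_s)$. Write $h_i=s_i'/s^a$ with $a$ large. After adding further functions $h_i$ with large $r_i$, the sections $s^a$ and $s_i'$ have no common zero.

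For $e$ large there are $c_i\in K^\times$ with $|c_i|\,|h_i(z)|^e<1$ and $|c_i|\,r_i^e>2$. Take $s_0=s^{ae}$ and $s_i=c_i(s_i')^e$. The closure of $N(\rho)$ lies in the set where all $|s_i|\leq\rho|s_0|$, and $s_0$ does not vanish on this set. This gives $\overline{N(2)}\subseteq W$. It also shows that at a boundary point of $N(\rho)$ some $|s_i/s_0|$ equals $\rho$.
\end{proof}

\begin{prop}\label{Colors}
Let $(W_\alpha)$ be a finite open cover of $X^\an$, and let $Y_\alpha\subseteq X$ be Zariski open sets with $W_\alpha\subseteq Y_\alpha^\an$. There are finitely many sections $s_\sigma$ of an ample line bundle without common zero, a color in $\{0,\dots,t\}$ for each $\sigma$, and a number $0<\theta<1$, such that the sets
$$U_\sigma=\{|s_\sigma|\geq\theta\max\nolimits_{\sigma'}|s_{\sigma'}|\}$$
have the following properties.
\begin{enumerate}
\item For each $\sigma$ there is an $\alpha$ with $U_\sigma\subseteq W_\alpha$ and $X_{s_\sigma}\subseteq Y_\alpha$.
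\item If $\sigma\neq\sigma'$ have the same color, then $U_\sigma\cap U_{\sigma'}=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: refinement.} This is the usual construction of a rational covering \cite[Section 8.2.2]{BGR}. Cover $X^\an$ by finitely many sets $N_\nu(1)$ from Lemma \ref{Nbhd}, each attached to some pair $(W_\alpha,Y_\alpha)$ and defined by sections $s_{\nu,i}$. Let $\psi_1,\dots,\psi_p$ be the products $\prod_\nu s_{\nu,i_\nu}$ in which $i_\nu=0$ for at least one $\nu$. At every point $\max_a|\psi_a|=\prod_\nu\max_i|s_{\nu,i}|$, because the point lies in some $N_\nu(1)$. So the $\psi_a$ have no common zero. If $\psi_a$ has the factor $s_{\nu,0}$, then every point where $|\psi_a|>\frac12\max_{a'}|\psi_{a'}|$ lies in $N_\nu(2)$. Hence for each $a$ there is an $\alpha(a)$ with
$$\{|\psi_a|>\tfrac12\max\nolimits_{a'}|\psi_{a'}|\}\subseteq W_{\alpha(a)}\qquad\text{and}\qquad X_{\psi_a}\subseteq Y_{\alpha(a)}.$$

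\emph{Step 2: bounded overlap.} Choose independent numbers $\lambda_a\in(0.9,1)$. At any point, at most $t+1$ of the quantities $\lambda_a|\psi_a|$ are maximal, since $t+2$ of them would give $t+1$ independent elements of $|\cH(z)^\times|$. The ratio of the $(t+2)$-nd largest of these quantities to the largest (taken to be $0$ if $p\leq t+1$) is continuous. By compactness it is everywhere smaller than some $\gamma\in(0.9,1)$, and this remains true after a small change of the $\lambda_a$. We may therefore assume instead that each $\lambda_a$ is a rational power of $|\pi|$.

The sets $\{\lambda_a|\psi_a|\geq\gamma\max_{a'}\lambda_{a'}|\psi_{a'}|\}$ lie in $W_{\alpha(a)}$, and no point belongs to more than $t+1$ of them. Replace $\psi_a$ by $c_a\psi_a^e$, where $e$ is large and divisible and $c_a\in K$ satisfies $|c_a|=\lambda_a^e$. Then the sets
$$T_a=\{|\psi_a|\geq|\pi|^{(t+1)^2}\max\nolimits_{a'}|\psi_{a'}|\}$$
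have the same two properties.

\emph{Step 3: coloring.} Put $n=(t+1)!$. For a set $\sigma\subseteq\{1,\dots,p\}$ of size $k$, with $1\leq k\leq t+1$, define
$$s_\sigma=\pi^{-kn}\prod_{a\in\sigma}\psi_a^{n/k}$$
and give $\sigma$ the color $k-1$. Let $\theta=|\pi|^{n/(t+2)}$.

Fix a point $z$ and write $|\psi_a|=|\pi|^{x_a}\max_{a'}|\psi_{a'}|$ there, with $x_a\in[0,\infty]$. Put
$$P_\sigma=\frac1{|\sigma|}\sum_{a\in\sigma}x_a-|\sigma|,\qquad P=\min_\sigma P_\sigma\leq-1.$$
Then $z\in U_\sigma$ if and only if $P_\sigma\leq P+\frac1{t+2}$. In that case $P_\sigma<0$, so $x_a\leq(t+1)^2$ and $z\in T_a$ for all $a\in\sigma$. This proves (1), with $\alpha=\alpha(a)$ for any $a\in\sigma$.

Suppose that $z\in U_\sigma\cap U_{\sigma'}$, where $\sigma\neq\sigma'$ both have size $k$. Then $|\sigma\cup\sigma'|\leq t+1$ by Step 2. The function $\Delta(\omega)=\sum_{a\in\omega}(x_a-P)-|\omega|^2$ vanishes on the empty set, and equals $|\omega|(P_\omega-P)\geq0$ on nonempty sets of size at most $t+1$. Therefore
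$$\frac{2k}{t+2}\geq\Delta(\sigma)+\Delta(\sigma')-\Delta(\sigma\cup\sigma')-\Delta(\sigma\cap\sigma')=|\sigma\cup\sigma'|^2+|\sigma\cap\sigma'|^2-2k^2\geq2.$$
This contradicts $k\leq t+1$ and proves (2).
\end{proof}

\section{Locally Isotropic Bundles}

In this section we prove the local-global principle. Let $\cV$ be a vector bundle and $\cL$ a line bundle on $X$, and let $q:\cV\to\cL$ be a quadratic form, possibly degenerate. Put
$$d=\binom{2t+1}{t},\qquad l=(t+1)d,\qquad m_t=(4t+1)l.$$
We assume throughout the section that
\begin{equation}\label{Hyp}
\text{for every }z\in X^\an,\text{ the fiber of $q$ over $\cH(z)$ contains $m_t$ hyperbolic planes.}
\end{equation}
The plan is to choose local hyperbolic bases that are nearly orthogonal to one another, add them up by means of Proposition \ref{Colors}, and correct the result by Hensel's lemma. As in \cite{Leep}, the last step treats an equation over $K(X)$ as a finite system of equations over $K$.

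Fix a continuous metric on $\cL$. A \emph{frame} on an open set $W\subseteq X^\an$ consists of a Zariski open set $Y$ with $W\subseteq Y^\an$, a section $\tau\in\cL(Y)$, and sections $e_1,\dots,e_l,f_1,\dots,f_l\in\cV(Y)$. We require that, at every point of $W$, $\|\tau\|>1$ and the sections
$$q(e_i),\quad q(f_i),\quad b(e_i,e_j),\quad b(f_i,f_j),\quad b(e_i,f_j)-\delta_{ij}\tau$$
have norm less than $|\pi|$. Two frames are \emph{orthogonal} at $z$ if their sections are defined at $z$ and $\|b(x,y)\|<|\pi|$ at $z$, for every vector $x$ of the first and every vector $y$ of the second. All these conditions are open.

\begin{lem}\label{Frames}
There is a finite open cover $(W_\alpha)$ of $X^\an$, with a frame $\Phi_\alpha$ on each $W_\alpha$, such that for $\alpha\neq\beta$ the frames $\Phi_\alpha$ and $\Phi_\beta$ are orthogonal on $W_\alpha\cap W_\beta$.
\end{lem}

\begin{proof}
Suppose at most $2t$ frames are given near a point $z$ lying over $x\in X$. Being orthogonal to their vectors imposes at most $4tl$ linear conditions on the fiber over $\cH(z)$. By \eqref{Hyp}, the solution space contains $l$ hyperbolic planes. Choose a local generator $\tau$ of $\cL$ with $\|\tau\|>1$ at $z$, and a hyperbolic basis of these planes for $q/\tau$. Since $K(x)$ is dense in $\cH(z)$, this basis can be approximated by sections of $\cV$ near $x$. We obtain a frame on a neighborhood of $z$ which is orthogonal there to the given frames.

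We now construct closed sets $X^\an=B_0\supseteq B_1\supseteq\dots\supseteq B_{t+1}$. At each \emph{level} $k=0,\dots,t$ we choose a finite ordered family of open sets $N_\alpha$ covering $B_k$, and a frame $\Phi_\alpha$ on a neighborhood of each $\overline{N_\alpha}$. Every $N_\alpha$ is of the form $N(\rho_\alpha)$ as in Lemma \ref{Nbhd}, and the numbers $\rho_\alpha$ of all levels together are independent. With $\alpha$ and $\alpha'$ ranging over level $k$, we put
$$C_\alpha=(B_k\cap N_\alpha)\setminus\bigcup_{\alpha'<\alpha}\overline{N_{\alpha'}},\qquad B_{k+1}=B_k\cap\bigcup_\alpha\partial N_\alpha.$$
The sets $C_\alpha$ of level $k$ are disjoint and open in $B_k$, and they cover $B_k\setminus B_{k+1}$. Let $\Omega_{\alpha\beta}$ be the open set on which $\Phi_\alpha$ and $\Phi_\beta$ are orthogonal. We also require:
\begin{equation}\label{Compat}
\text{if $\beta$ has higher level than $\alpha$, then }\ \overline{N_\beta}\subseteq\Omega_{\alpha\beta}\ \text{ or }\ \overline{N_\beta}\cap\overline{C_\alpha}=\emptyset.
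\end{equation}

Suppose the levels below $k\leq t$ have been constructed, and let $z\in B_k$. By independence, $z$ lies on at most $t$ of the boundaries $\partial N_\alpha$. If $z\in\overline{C_\alpha}$, then either $z\in\partial N_\alpha$, or $\alpha$ is the first index of its level with $z\in N_\alpha$. So $z$ lies in at most $t+k\leq2t$ of the sets $\overline{C_\alpha}$. Choose a frame near $z$ orthogonal to the corresponding frames. Apply Lemma \ref{Nbhd} to a neighborhood of $z$ on which this holds and which misses all the other sets $\overline{C_\alpha}$. Finitely many of the resulting sets $N(1)$ cover $B_k$. We enlarge them to sets $N(\rho_\beta)$, with new independent numbers $\rho_\beta\in(1,2)$. This completes level $k$. A point of $B_{t+1}$ would lie on $t+1$ boundaries, so $B_{t+1}=\emptyset$.

Finally we choose open sets $W_\alpha\subseteq N_\alpha$ by descending induction on the level, so that those of level at least $k$ cover $B_k$. Let $G\supseteq B_{k+1}$ be the union of those of level greater than $k$. The sets $C_\alpha\setminus G$ of level $k$ partition the compact set $B_k\setminus G$ into relatively open subsets, so they are compact. Choose pairwise disjoint open neighborhoods $W_\alpha\subseteq N_\alpha$ of them. By \eqref{Compat} we can take $W_\alpha$ disjoint from the closed set $\overline{N_\beta}\setminus\Omega_{\alpha\beta}$, for every $\beta$ of higher level. Then $W_\alpha\cap W_\beta\subseteq\Omega_{\alpha\beta}$ for all $\alpha\neq\beta$.
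\end{proof}

From now on we index the vectors of a frame by pairs $(k,j)$ with $0\leq k\leq t$ and $1\leq j\leq d$.

\begin{lem}\label{Glue}
There are a line bundle $\cN$ such that $\cA=\cL\otimes\cN^{\otimes2}$ is ample, sections $g_0,\dots,g_t$ of $\cA$ without common zero, and global sections $\mathbf e_{kj},\mathbf f_{kj}$ of $\cV\otimes\cN$ with the following property. Each of the sections
\begin{equation}\label{Errors}
q(\mathbf e_{kj}),\quad q(\mathbf f_{kj}),\quad b(\mathbf e_{kj},\mathbf e_{k'j'}),\quad b(\mathbf f_{kj},\mathbf f_{k'j'}),\quad b(\mathbf e_{kj},\mathbf f_{k'j'})-\delta_{kk'}\delta_{jj'}g_k
\end{equation}
of $\cA$ has absolute value at most $|\pi|\max_i|g_i|$ everywhere on $X^\an$.
\end{lem}

\begin{proof}
Apply Proposition \ref{Colors} to the cover of Lemma \ref{Frames}, with $Y_\alpha$ the Zariski open set of $\Phi_\alpha$. Give the line bundle $\cN_0$ of the $s_\sigma$ the metric with $\max\|s_\sigma\|=1$. For each $\sigma$ choose $\alpha$ as in part (1) of that proposition, and write $\tau^\sigma,e^\sigma_{kj},f^\sigma_{kj}$ for the sections of $\Phi_\alpha$. For a large integer $M$ put $\cN=\cN_0^{\otimes M}$ and
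$$\mathbf e_{kj}=\sum_\sigma s_\sigma^Me^\sigma_{kj},\qquad\mathbf f_{kj}=\sum_\sigma s_\sigma^Mf^\sigma_{kj},\qquad g_k=\sum_\sigma s_\sigma^{2M}\tau^\sigma,$$
where each sum runs over the $\sigma$ of color $k$. For large $M$ these sections are global and $\cA$ is ample.

Let $\xi$ be a section of $\cL$ over $X_{s_\sigma s_{\sigma'}}$. Some $(s_\sigma s_{\sigma'})^{M_0}\xi$ is a global section, and so has bounded norm. Outside $U_\sigma\cap U_{\sigma'}$ we have $\|s_\sigma s_{\sigma'}\|<\theta$. Hence, for all large $M$,
\begin{equation}\label{Decay}
\|(s_\sigma s_{\sigma'})^M\xi\|\leq|\pi|\qquad\text{outside }U_\sigma\cap U_{\sigma'}.
\end{equation}

Each section in \eqref{Errors} expands into a sum of terms $(s_\sigma s_{\sigma'})^M\xi$ with $\xi$ independent of $M$. In every term, $\|\xi\|<|\pi|$ on $U_\sigma\cap U_{\sigma'}$:
\begin{itemize}
\item If $\sigma=\sigma'$, this is the definition of a frame.
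\item If $\sigma\neq\sigma'$ have the same color, the intersection is empty.
\item If the colors $k$ and $k'$ differ, then $\xi$ pairs either vectors of two different frames, or two vectors of one frame with different indices $(k,j)$ and $(k',j')$.
\end{itemize}
Together with \eqref{Decay}, this shows that for large $M$ the sections \eqref{Errors} have norm at most $|\pi|$ everywhere.

Given $z$, choose $\sigma$ with $\|s_\sigma\|=1$ at $z$, and let $k$ be its color. The term $s_\sigma^{2M}\tau^\sigma$ of $g_k$ has norm greater than $1$ at $z$. The other terms of $g_k$ have norm at most $|\pi|$ there, by \eqref{Decay} and Proposition \ref{Colors}(2). So $\max_i\|g_i\|>1$ everywhere, and the lemma follows.
\end{proof}

\begin{thm}\label{Global}
If $q:\cV\to\cL$ satisfies \eqref{Hyp}, then $q$ is isotropic over $K(X)$.
\end{thm}

\begin{proof}
We keep the notation of Lemma \ref{Glue}. Since $\cA$ is ample, the morphism $(g_0:\dots:g_t):X\to\mathbb P^t_K$ is finite and surjective. So the $g_i$ are algebraically independent, and the domain $S=\bigoplus_{n\geq0}H^0(X,\cA^{\otimes n})$ is finite over $K[g]=K[g_0,\dots,g_t]$. Put
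$$R_n=\{s\in H^0(X,\cA^{\otimes n}):|s|\leq\max\nolimits_i|g_i|^n\text{ on }X^\an\},\qquad R=\bigoplus_{n\geq0}R_n.$$
Then $R$ is a graded $O[g]$-algebra, and the sections \eqref{Errors} lie in $\pi R_1$.

We claim that $R$ is a finite $O[g]$-module. The minimal polynomial of $s\in R_n$ over $K(g)$ has homogeneous coefficients in $K[g]$. Every extension to $K(X)$ of the Gauss absolute value of $K(g_1/g_0,\dots,g_t/g_0)$ is a point of $X^\an$ at which $|s/g_0^n|\leq1$. So these coefficients have Gauss norm at most $1$, and $s$ is integral over $O[g]$. The integral closure of the normal noetherian ring $O[g]$ in the fraction field of $S$ is a finite module, as the characteristic is $0$. This proves the claim. In particular, each $R_n$ is a free $O$-module of finite rank.

Suppose $R$ is generated as a module in degrees at most $c$. Choose $h>c$ and put $D=(t+1)h$. Let $\phi_1,\dots,\phi_d\in R_D$ be the monomials of degree $t+1$ in $g_0^h,\dots,g_t^h$. We show that the $O$-linear map
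$$\Lambda:R_D^{\,l}\longrightarrow R_{2D+1},\qquad\Lambda(y)=\sum_{k,j}g_k\phi_jy_{kj},$$
is surjective. The target is spanned by elements $g_0^{a_0}\cdots g_t^{a_t}r$, with $r$ homogeneous of degree at most $c$. For such an element $\sum a_i\geq2D+1-c$, and so
$$\sum_i\lfloor a_i/h\rfloor>\frac{2D-c}{h}-(t+1)>t.$$
Hence some $\phi_j$ divides $g_0^{a_0}\cdots g_t^{a_t}$. Since $\sum a_i>D$, so does some $g_k\phi_j$. Thus $\Lambda$ is surjective, and it has an $O$-linear right inverse $\iota$.

For $y\in R_D^{\,l}$ consider the section
$$x(y)=\sum_{k,j}\phi_j\mathbf e_{kj}+\sum_{k,j}y_{kj}\mathbf f_{kj}$$
of $\cV\otimes\cN\otimes\cA^{\otimes D}$. As the sections \eqref{Errors} lie in $\pi R_1$, we have
$$q(x(y))=\Lambda(y)+\pi Q(y),$$
where $Q:R_D^{\,l}\to R_{2D+1}$ is a polynomial map with coefficients in $O$. The contraction $w\mapsto-\pi Q(\iota w)$ has a fixed point $w\in\pi R_{2D+1}$. For $y=\iota w$ we get $q(x(y))=0$.

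It remains to see that $x(y)\neq0$. We have $b(x(y),\mathbf f_{01})\equiv g_0\phi_1\pmod{\pi R_{D+1}}$. Evaluating at a point above the Gauss absolute value shows that $g_0\phi_1\notin\pi R_{D+1}$. So $x(y)$ is nonzero, and it gives an isotropic vector at the generic point of $X$.
\end{proof}

\section{Function Fields and $u(F)$}

In this section we apply Theorem \ref{Global} to an arbitrary form over a function field. A given extension of the form to a projective model may have very small rank at some points, so we first construct a better one.

\begin{lem}\label{Model}
Let $F/K$ be finitely generated of transcendence degree $t\geq1$, and let $q=\langle a_1,\dots,a_n\rangle$ with $a_i\in F^\times$. There are a birational morphism $X\to X_0$ of smooth projective models of $F/K$, and a quadratic bundle $\cV\to\cL$ on $X$ with generic fiber $q$, with the following property. For each $x\in X$, with image $x_0\in X_0$, there is an $h\in\{0,\dots,t\}$ such that $\trdeg(K(x_0)/K)\leq t-h$ and the fiber at $x$ contains, up to a scalar, a nonsingular form of dimension at least $n/2^h$ defined over $K(x_0)$.
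\end{lem}

\begin{proof}
By resolution of singularities \cite{Hir}, choose $X_0$ so that the divisors of all the $a_i$ are supported on a strict normal crossing divisor.

To every sequence $(Z_1,\dots,Z_k)$ of distinct components of this divisor we attach a set $I(Z_1,\dots,Z_k)\subseteq\{1,\dots,n\}$ and, if $k\geq1$, a number $c(Z_1,\dots,Z_k)\in\{0,1\}$. The empty sequence gets the whole set. For $k\geq1$, split $I(Z_1,\dots,Z_{k-1})$ according to the parity of the order of $a_i$ along $Z_k$. Let $I(Z_1,\dots,Z_k)$ be a part containing at least half of the elements, and let $c(Z_1,\dots,Z_k)$ be its parity. For an ordering $\omega=(Z_1,\dots,Z_p)$ of all the components put
$$D_\omega=\sum_{k=1}^p\bigl(2k+c(Z_1,\dots,Z_k)\bigr)Z_k,$$
and let $\cI=\sum_\omega\cO_{X_0}(-D_\omega)$.

Suppose $x_0$ lies on exactly $h$ components, so that $\trdeg(K(x_0)/K)\leq t-h$. Given $\omega$, move these $h$ components to the front, keeping their relative order. None of their coefficients increases. Indeed, a component that keeps its position also keeps its predecessors, while one that moves from position $k$ to position $k'<k$ gets a coefficient at most $2k'+1<2k$. Hence $\cI_{x_0}$ is generated by the local equations $\tau$ of those $D_\omega$ for which $\omega$ begins with the components through $x_0$.

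Take such an $\omega=(Z_1,\dots,Z_p)$, with local equation $\tau$. For each $i\in I(Z_1,\dots,Z_h)$, the function $a_i/\tau$ has even order along every prime divisor through $x_0$. Therefore
\begin{equation}\label{Units}
a_iy_i^2=\tau u_i\qquad\text{for some }y_i\in F^\times\text{ and }u_i\in\cO_{X_0,x_0}^\times,
\end{equation}
and this holds for at least $n/2^h$ indices $i$.

Choose $X\to X_0$ with $X$ smooth and $\cL=\cI\cO_X$ invertible. The sheaf $\cV_i=\{y\in F:a_iy^2\in\cL\}$ is the sheaf of a divisor on $X$, so it is invertible. The form $q$ maps $\cV=\bigoplus\cV_i$ to $\cL$. If $x$ maps to $x_0$, then one of the elements $\tau$ above generates $\cL_x$. By \eqref{Units}, the fiber of $q/\tau$ at $x$ contains the diagonal form with entries $u_i(x_0)$.
\end{proof}

\begin{thm}\label{Main}
Let $F/K$ be finitely generated of transcendence degree $t\geq1$. If $u_j(K)\leq2^jU$ for $0\leq j\leq t$, then $u(F)\leq2^tU+2^{t+1}m_t$.
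\end{thm}

\begin{proof}
Let $q$ be a nonsingular form of dimension $n>2^t(U+2m_t)$ over $F$, and apply Lemma \ref{Model}. Let $z\in X^\an$ have image $z_0\in X_0^\an$. For some $h\leq t$, the fiber over $\cH(z)$ contains, up to a scalar, a nonsingular form defined over $\cH(z_0)$ of dimension at least
$$n/2^h>2^{t-h}U+2m_t.$$
For the same $h$ we have $u(\cH(z_0))\leq u_{t-h}(K)\leq2^{t-h}U$. So this form has Witt index at least $m_t$. Thus \eqref{Hyp} holds, and $q$ is isotropic by Theorem \ref{Global}.
\end{proof}

\begin{cor}\label{Dyadic}
Suppose $\chr(\kappa)=2$, and let $F/K$ be finitely generated of transcendence degree $t\geq1$. Then
$$2^{t+1}[\kappa:\kappa^2]\leq u(F)\leq2^{t+2}[\kappa:\kappa^2]+2^{t+1}m_t.$$
In particular, $u(F)$ is finite if and only if $\kappa$ has finite $2$-rank.
\end{cor}

\begin{proof}
The lower bound is in Remark \ref{Lower}. By Theorem \ref{Local} we can take $U=4[\kappa:\kappa^2]$ in Theorem \ref{Main}.
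\end{proof}

\begin{cor}\label{Nondyadic}
Suppose $\chr(\kappa)\neq2$, and let $F/K$ be finitely generated of transcendence degree $t\geq1$. Assume that $u(\kappa')\leq2^jU_0$ for every finitely generated extension $\kappa'/\kappa$ of transcendence degree $j\leq t$. Then $u(F)\leq2^{t+1}(U_0+m_t)$.
\end{cor}

\begin{proof}
Let $E$ be one of the completions in the definition of $u_j(K)$, with $j\leq t$. Let $\Gamma$ be its value group and put $i=\trdeg(\widetilde E/\kappa)$. By \eqref{Abh}, $\Gamma$ has rational rank at most $1+j-i$, so $|\Gamma/2\Gamma|\leq2^{1+j-i}$. Every form over $\widetilde E$ is defined over a finitely generated extension of $\kappa$, so $u(\widetilde E)\leq2^iU_0$. Grouping the entries of a diagonal form by their classes in $\Gamma/2\Gamma$ and applying Hensel's lemma gives
$$u(E)\leq|\Gamma/2\Gamma|\,u(\widetilde E)\leq2^{j+1}U_0.$$
Now take $U=2U_0$ in Theorem \ref{Main}.
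\end{proof}

For perfect $\kappa$, Theorem \ref{Curves} gives $u(F)\leq8$, which recovers the result of \cite{PS14}. For finite $\kappa$, Leep's bound $2^{t+2}$ is better than the two corollaries. Likewise, for $t=1$ the bound of \cite{HHK} is that of Corollary \ref{Nondyadic} without the term $m_t$. By Remark \ref{Lower}, when $\kappa=\mathbb F_2(\beta_1,\dots,\beta_r)$ Corollary \ref{Dyadic} determines $u(K(x_1,\dots,x_t))$ up to an error independent of $r$: it lies between $2^{r+t+2}$ and $2^{r+t+2}+2^{t+1}m_t$.

Finally, a field of characteristic $0$ with finite $u$-invariant has bounded symbol length in $H^n(F,\mu_2)$ for every $n$, by \cite[Theorem 1]{Sal} (see also \cite{Kra}, and \cite{CM} for characteristic $2$). By Corollary \ref{Dyadic}, this applies to every finitely generated extension of $K$ whenever $\kappa$ has characteristic $2$ and finite $2$-rank.

\end{document}
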